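\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Fc}{\mathcal{F}}
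\newcommand{\Ec}{\mathcal{E}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Characterizing locally symmetric spaces]{Characterizing locally symmetric spaces by totally geodesic submanifolds of high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed negatively curved $n$-manifold with infinitely many maximal closed totally geodesic submanifolds of dimension $k$ is locally symmetric and arithmetic, provided that $k>n/2$ or $k\geq 2\log_2 n+3$. The metric is only assumed to be smooth. This establishes a conjecture of Filip, Fisher, and Lowe for all but logarithmically many values of $k$.
\end{abstract}

\maketitle

\section{Introduction}

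Suppose $M$ is a closed connected $n$-manifold with a $C^\infty$ Riemannian metric of negative sectional curvature. This hypothesis is in force throughout. By a \emph{geodesic submanifold} of $M$ we mean a closed, connected, immersed, totally geodesic submanifold of dimension at least two. Immersions with the same set of tangent planes are identified. A proper geodesic submanifold is \emph{maximal} if it lies in no other proper one.

For instance, suppose $M$ is an arithmetic quotient of real, complex, or quaternionic hyperbolic space defined by a Hermitian form in at least four variables. Then rational hyperplanes produce infinitely many maximal geodesic submanifolds, of codimension one, two, or four. Filip, Fisher, and Lowe proposed that such abundance characterizes symmetric metrics.

\begin{conjecture}\cite[Conjecture 4.2.1]{FFL}\label{conj}
If $M$ contains infinitely many maximal geodesic submanifolds, then $M$ is a locally symmetric space of rank one.
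\end{conjecture}

They proved this for hypersurfaces in real analytic manifolds. The goal of this paper is to treat higher codimension, which we allow to be exponentially large compared with the dimension of the submanifolds.

\begin{definition}
For $k\geq 2$ let $a(k)=2^{\phi}$, where $\phi$ is the number of integers $0<j\leq k-2$ with $j\equiv 0,1,2,4 \pmod 8$. We call a dimension $2\leq k\leq n$ \emph{large} if
\begin{align*}
n-k<\max\{k,a(k)\}.
\end{align*}
\end{definition}

Since $a(k)\geq 2^{(k-3)/2}$, the dimension $k$ is large whenever $k>n/2$ or $k\geq 2\log_2n+3$. When $n=1000$, for example, every $k\geq 20$ is large. If $k$ is large then so is every dimension between $k$ and $n$.

\begin{theorem}\label{thm:main}
Suppose $M$ contains infinitely many maximal geodesic submanifolds of large dimension. Then $M$ is an arithmetic locally symmetric space of rank one.
\end{theorem}

\begin{remark}
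We make no claim about Conjecture~\ref{conj} in the remaining dimensions. Largeness enters only through Lemma~\ref{lem:top}.
\end{remark}

Theorem~\ref{thm:main} follows from a finiteness theorem with no maximality assumption.

\begin{theorem}\label{thm:finite}
There is a finite collection of locally symmetric geodesic submanifolds of $M$ such that, with finitely many exceptions, every geodesic submanifold of large dimension lies in one of them.
\end{theorem}

The collection may be empty, and it may consist of $M$ itself. In codimension two Theorem~\ref{thm:finite} gives a characterization of ball quotients:

\begin{corollary}\label{cor:kahler}
Suppose $M$ is K\"ahler of complex dimension at least three. If infinitely many geodesic submanifolds of $M$ are complex hypersurfaces, then $M$ is homothetic to an arithmetic quotient of the complex hyperbolic ball.
\end{corollary}

Let $\Zc_k\subset\Gr_k(TM)$ be the set of tangent planes of complete totally geodesic immersed $k$-manifolds. This is a compact lamination, and normalized volumes of geodesic submanifolds accumulate on \emph{invariant measures} on it (see Section~\ref{sec:prelim}). Most of the paper is devoted to the following variable curvature analogue of Ratner's measure classification.

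\begin{theorem}\label{thm:measure}
Suppose $k$ is large and $\mu$ is an invariant measure on $\Zc_k$. Then $\mu$-almost every plane is tangent to a geodesic submanifold which either has dimension $k$ or is locally symmetric.
\end{theorem}

The central step adapts an idea from A.~Zimmer's characterization of the unit ball~\cite[Theorem 8.2]{Z}. He differentiates the invariance of a boundary under a bi-proximal automorphism and then iterates. This forces invariance under two opposite unipotent groups, and so under the simple group they generate. We rescale a different object, namely the infinitesimal deformations of a leaf which vanish along a given geodesic. This space turns out to vary polynomially along two opposite unipotent groups, and a simple Lie algebra therefore acts on the deformations (Section~\ref{sec:rescale}). From this we show that $M$ contains, to infinite order along the leaves, a larger symmetric space (Section~\ref{sec:osc}). Contact of infinite order is enough to run Ratner's polynomial divergence argument (Section~\ref{sec:measure}).

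\section{Some prior results}

\subsection{The locally symmetric setting}
Here limits of geodesic submanifolds are described by the theorems of Ratner~\cite{R} and Mozes--Shah~\cite{MS}. Fisher, Lafont, Miller, and Stover~\cite{FLMS} proved finiteness results for many non-arithmetic hyperbolic manifolds. The general statement is the following.

\begin{theorem}\label{thm:arith}
A closed locally symmetric space of negative curvature with infinitely many maximal geodesic submanifolds is arithmetic.
\end{theorem}

The real and complex cases are due to Bader, Fisher, Miller, and Stover~\cite{BFMS1,BFMS2}; see also~\cite{MM,BU}. In the other cases all lattices are arithmetic~\cite{C,GS}.

\subsection{The variable curvature setting}
Generic metrics in dimension at least four have no proper geodesic submanifolds~\cite{MW}. Zeghib~\cite{Ze} proved a finiteness theorem for totally geodesic hypersurfaces without self-intersections. The closest result to ours is:

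\begin{theorem}\cite{FFL}
Suppose $M$ is real analytic, $n\geq3$, and $M$ has infinitely many geodesic submanifolds of dimension $n-1$. Then $M$ has constant curvature.
\end{theorem}

The proof uses the fact that $\Zc_{n-1}$ is an analytic set, whose dimension must jump if it has infinitely many compact leaves. Section~\ref{sec:hull} is a measure theoretic substitute for this observation. Related questions have since been studied for magnetic flows~\cite{MT}, products~\cite{H}, and Anosov flows~\cite{Zh}.

\subsection{Sources of the methods}
Several other ingredients have precedents. Ferus~\cite{F} related totally geodesic foliations to vector fields on spheres. The Killing fields in Section~\ref{sec:killing} are an infinitesimal form of the isometric orthogonal holonomy of such foliations, as used by Cairns and Ghys~\cite{CG}. The vanishing of invariant tensors with the wrong growth rate is standard in the study of Anosov flows~\cite{BFL}. Our use of the Borel density theorem follows R.~Zimmer~\cite{RZ}, and we follow Einsiedler's presentation~\cite{E} of Ratner's argument.

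\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Let $\wt M$ be the universal cover, $\Gamma$ the deck group, and $\pi:\Gr_k(TM)\to M$ the projection. We use the same symbol for a plane and a lift of it to $\wt M$. The Jacobi equation is $s''+R(s,\gamma')\gamma'=0$. For points of a compact manifold, $x=y+O(\epsilon)$ means $\dist(x,y)\leq C\epsilon$.

\subsection{The lamination}
For a plane $z$ and $v\in z$ let $\Psi(z,v)$ be the parallel translate of $z$ along $\exp(tv)$, $0\leq t\leq1$. By a theorem of Cartan (see~\cite{BCO}), $L_z=\exp(z)\subset\wt M$ is totally geodesic if and only if every plane $z'=\Psi(z,v)$ satisfies $R(z',z')z'\subset z'$. Hence $\Zc_k$ is compact. The tangent planes of $L_z$ project to the \emph{leaf} of $\Zc_k$ through $z$, and we also call $L_z$ a leaf.

Compact leaves are the same as geodesic submanifolds. There are countably many of them, since a lift is determined by the limit set of its stabilizer, which is a finitely generated subgroup of $\Gamma$.

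Let $D\subset\Gr_k(TM)$ be a small disc transverse to a leaf, $e(z):\Rb^k\to z$ a smooth frame, and $B\subset\Rb^k$ a small ball. Then $(z,c)\mapsto\Psi(z,e(z)c)$ identifies $D\times B$ with an open set, in which $\Zc_k$ is $(D\cap\Zc_k)\times B$. We call this a \emph{flow box}, and the sets $\{z\}\times B$ in $\Zc_k$ \emph{plaques}.

\subsection{Invariant measures}
Parallel transport along geodesics defines a flow $g_t$ on the pairs $(z,v)$ with $z\in\Zc_k$ and $v\in z$ a unit vector. A probability measure $\mu$ on $\Zc_k$ is \emph{invariant} if its lift $\wh\mu$, which is uniform on each sphere, is $g_t$-invariant.

\begin{observation}
A probability measure $\mu$ is invariant if and only if, in every flow box, it is the integral of the Riemannian volumes of the plaques against a measure $\tau$ on $D$.
\end{observation}

\begin{proof}
Such measures are invariant by Liouville's theorem. Conversely, differentiate $(z,v)\mapsto\ip{Y(z),v}$ along the flow, where $Y(z)\in z$ is smooth. We find that the leafwise divergence of $Y$ has integral zero. So the conditional measures on plaques are multiples of volume.
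\end{proof}

The invariant measures form a compact convex set. If $\mu$ is an extreme point, then every Borel union of leaves has measure $0$ or $1$. By Choquet's theorem it suffices to prove Theorem~\ref{thm:measure} for extreme points.

\emph{From now until the end of the proof of Proposition~\ref{prop:extra}, we assume that $k$ is large and that $\mu$ is an extreme invariant measure on $\Zc_k$ which is not carried by a compact leaf.}

\subsection{Infinitesimal deformations}
If $L$ is totally geodesic, the first variation of its second fundamental form along a normal field $s$ is $\nabla^2_{X,Y}s+R(s,X)Y$. Let $\Vc(L)$ be the space of normal fields with
\begin{align}\label{eq:def}
\nabla^2_{X,Y}s=-R(s,X)Y \quad\text{for all } X,Y\in TL.
\end{align}
The Killing fields of $L$ satisfy the same equation, and we denote their Lie algebra by $\Kc(L)$. A solution is determined by its \emph{jet} $(s(x),\nabla s(x))$ at one point. If $\norm{s}_x$ is the norm of this jet, then
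\begin{align}\label{eq:growth}
\norm{s}_y\leq e^{C_0\dist(x,y)}\norm{s}_x,
\end{align}
where $C_0$ depends only on a curvature bound.

A \emph{field} is a $\Gamma$-equivariant choice of a subspace of $\Vc(L)$, or of $\Kc(L)$, for almost every leaf $L$, whose jets depend measurably on $z$. For example $\Kc(L)$ is a field, since the jets of Killing fields form a closed set.

\section{A smooth hull and its tangent space}\label{sec:hull}

Let $m$ be the least dimension of an embedded $C^\infty$ submanifold $O\subset\Gr_k(TM)$ with $\mu(O)>0$. We call any such $O$ of dimension $m$ a \emph{hull}.

\begin{lemma}\label{lem:flat}
A smooth function on a hull vanishes to infinite order at $\mu$-almost every one of its zeros. In particular, two hulls are tangent at almost every common point.
\end{lemma}

\begin{proof}
A zero of finite order is a regular zero of some partial derivative. So these zeros lie in countably many submanifolds of dimension $m-1$. For the second assertion, restrict local defining functions of one hull to the other.
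\end{proof}

Suppose a hull meets a flow box in positive measure. By the theorems of Fubini and Sard, it meets some slice $D\times\{c\}$ in a submanifold $D_0\times\{c\}$ of dimension $m-k$ with $\tau(D_0)>0$. Then $D_0\times B$ is a hull, which we call a \emph{product hull}.

Changes of flow box coordinates extend holonomy maps to local diffeomorphisms of transversals. The leaves through $D_0$ have full measure, so countably many product hulls cover a set of full measure.

Also $m>k$. Otherwise some leaf has positive measure, and hence finite volume. Its injectivity radius is bounded below, so it is compact, which we have excluded. In particular every plaque has measure zero.

The Levi-Civita connection identifies the quotient of $T_z\Gr_k(TM)$ by the tangent space of the leaf with the space $z^\perp\oplus\operatorname{Hom}(z,z^\perp)$ of jets of normal fields.

\begin{proposition}\label{prop:tangent}
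There is a field $V=V_L\subset\Vc(L)$ of dimension $d=m-k>0$ with the following property. For each hull $O$ and almost every $z\in O$, the jets of $V$ at $z$ form the quotient of $T_zO$ by the tangent space of the leaf.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:flat} it is enough to consider our countable family of product hulls. Let $O$ be one of them, with a smooth frame $e(z)$. The second fundamental form of $\exp(z)$ at $\exp(e(z)c)$ is a smooth function of $(z,c)\in O\times\Rb^k$ which vanishes for $z\in\Zc_k$. Apply Lemma~\ref{lem:flat} for a countable dense set of $c$. At almost every $z$, the derivative in $z$ then vanishes for all $c$.

So each vector in $T_zO$ gives a variation of $L_z$ whose normal part $s$ lies in $\Vc(L_z)$. The jet of $s$ is the class of that vector. Let $V(z)$ be the resulting $d$-dimensional space. Almost everywhere it is independent of $O$.

Let $F_c(z)$ be the tangent plane of $\exp(z)$ at $\exp(e(z)c)$. For almost every $(z,c)$, the point $F_c(z)$ lies in a hull $O'$ of our family and $V(F_c(z))$ is defined. Lemma~\ref{lem:flat}, applied to defining functions of $O'$ composed with $F_c$, gives $dF_c(T_zO)\subset TO'$ almost everywhere on $F_c^{-1}(O')$. Modulo leaf directions, $dF_c$ sends the jet of $s$ at $z$ to its jet at $F_c(z)$. Thus $V(z)=V(F_c(z))$, and $V(z)$ is essentially constant on almost every leaf.
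\end{proof}

\section{The structure of infinitesimal deformations}

Let $L$ be a complete totally geodesic $k$-manifold in a simply connected complete manifold of pinched negative curvature. Let $\gamma$ be a unit speed geodesic in $L$ and $v=\gamma'$. Along $\gamma$, Equation~\eqref{eq:def} transports jets $(s,\sigma)$ by
\begin{align*}
s'=\sigma(v),\qquad \sigma'=-R(s,v)|_{TL}.
\end{align*}
We consider this on the bundle $J$ of normal jets, or on the bundle $J=TL\oplus\mf{so}(TL)$ of Killing jets. In either case there is an invariant splitting $J=J^s\oplus J^0\oplus J^u$, depending continuously on $(T_xL,v)$:
\begin{enumerate}
\item $J^0$ is defined by $s\in\Rb v$ and $\sigma(v)=0$. Its elements are parallel.
\item $J^s$ consists of the stable Jacobi fields $s\perp v$, with $\sigma(t)=\int_t^\infty R(s,v)|_{TL}$ in a parallel frame. Its elements decay at a uniform exponential rate as $t\to\infty$.
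\item $J^u$ is the space $J^s$ of the reversed geodesic.
\end{enumerate}

\begin{definition}
A subspace $W$ of $\Vc(L)$ or $\Kc(L)$ is \emph{split} if $W=W^s_\gamma\oplus W^0_\gamma\oplus W^u_\gamma$ for every geodesic $\gamma$ in $L$, where $W^*_\gamma$ consists of the elements of $W$ with jets in $J^*$.
\end{definition}

If $W$ is split, the three projections depend continuously on $v$. The unit tangent bundle of $L$ is connected, so their ranks are constant and $\dim W^s_\gamma=\dim W^u_\gamma$. By~\eqref{eq:growth}, $W^s_\gamma$ depends only on $\gamma(\infty)$. When $W\subset\Vc(L)$, the space $W^0_\gamma$ consists of the elements of $W$ vanishing on $\gamma$.

\begin{lemma}\label{lem:split}
Every field is split on almost every leaf.
\end{lemma}

\begin{proof}
Let $\delta(z,v)$ be the distance, in the Grassmannian of $J$, from the jets of the field to the set of sums of subspaces of $J^s$, $J^0$, and $J^u$. Any subspace of $J$ is the direct sum of a subspace of $J^s$, the graph of a map from a subspace of $J^0$ to $J^s$, and the graph of a map from a subspace of $J^u$ to $J^s\oplus J^0$. Under forward transport the norms of these two maps tend to zero. So $\delta\circ g_t\to0$ pointwise.

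Since $\wh\mu$ is invariant, $\delta=0$ almost everywhere. Finally, $\delta$ is continuous along each leaf.
\end{proof}

\begin{lemma}\label{lem:top}
Suppose $L$ has codimension $r<\max\{k,a(k)\}$ and $W'\subset W\subset\Vc(L)$ are split. If $W^0_\gamma\subset W'$ for every $\gamma$, then $W'=W$.
\end{lemma}

\begin{proof}
Suppose $Q=W/W'\neq0$. For $\xi=\gamma(\infty)$ let $Q(\xi)$ be the image of $W^s_\gamma$. Any two points $\xi\neq\eta$ of $\partial L\cong S^{k-1}$ are joined by a geodesic, so $Q=Q(\xi)\oplus Q(\eta)$. Let $q=\dim Q(\xi)$. Then
\begin{align*}
q=\dim W^s_\gamma-\dim (W')^s_\gamma\leq r.
\end{align*}
By Proposition~\ref{prop:adams}, $q\geq a(k)$ and $q\geq k-1$. Hence $r<k$, and $q=r=k-1$.

It follows that $(W')^s_\gamma=0$. So the elements of $W'$ vanish on every geodesic, and $W'=0$. Now $\dim W=2r>r$, so some non-zero $s\in W$ vanishes at a given point. Since $k>r$, there is a unit vector $v$ at that point with $\nabla_vs=0$. Then $s\in W^0_\gamma\subset W'=0$ for the geodesic $\gamma$ tangent to $v$, a contradiction.
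\end{proof}

The span of the spaces $V^0_\gamma$ is itself a field, so the two lemmas imply:

\begin{corollary}\label{cor:span}
For almost every leaf, $V$ is spanned by the spaces $V^0_\gamma$. In particular $V^0_\gamma\neq0$ for every $\gamma$.
\end{corollary}

\section{Finding Killing fields}\label{sec:killing}

\begin{theorem}\label{thm:sym}
There is a rank one symmetric space $X$ to which almost every leaf $L\subset\wt M$ is isometric.
\end{theorem}

\begin{lemma}\label{lem:wronskian}
For almost every leaf, $\Kc(L)\neq0$.
\end{lemma}

\begin{proof}
For $s_1,s_2\in V$ consider the one-form
\begin{align*}
\omega(v)=\ip{\nabla_vs_1,s_2}-\ip{s_1,\nabla_vs_2}.
\end{align*}
Along a geodesic, $\omega(\gamma')$ is the Wronskian of two Jacobi fields and so is constant. Thus $\omega$ is dual to a Killing field.

Choose $x$ where $E_x=\{s(x):s\in V\}$ has maximal dimension, so that $E$ is a smooth bundle near $x$. By Corollary~\ref{cor:span} some non-zero $s_1\in V$ vanishes at $x$. Then $\nabla s_1(x)$ is non-zero and takes values in $E_x$. Choosing $v$ and $s_2$ with $s_2(x)=\nabla_vs_1\neq0$ gives $\omega(v)\neq0$.
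\end{proof}

\begin{lemma}\label{lem:transitive}
Suppose $\mf q\subset\Kc(L)$ is split and non-zero. Then the values of $\mf q$ span $T_xL$ for some $x$.
\end{lemma}

\begin{proof}
Choose $Y\in\mf q$ and $x$ with $Y(x)\neq0$. For a unit vector $v\in T_xL$, the stable and unstable components of $Y$ along the geodesic tangent to $v$ are orthogonal to $v$. So the remaining component, which lies in $\mf q$, has value $\ip{Y(x),v}v$ at $x$. These vectors span $T_xL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
By Lemmas~\ref{lem:split}, \ref{lem:wronskian}, and~\ref{lem:transitive}, the group $\Isom_0(L)$ has an open orbit and so is transitive.

If the radical of $\Kc(L)$ were non-zero, the last non-zero term of its derived series would be a field. By the same lemmas, commuting Killing fields would then span some tangent space, and $L$ would be flat near that point. So $\Isom_0(L)$ is semisimple.

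Its central elements have constant displacement and hence are trivial. Point stabilizers are maximal compact subgroups by Cartan's fixed point theorem. Thus $L$ is symmetric, and it has rank one because its curvature is negative. The isometry type is almost everywhere constant since $\mu$ is extreme.
\end{proof}

\section{Rescaling with transvections}\label{sec:rescale}

For $x\in L$ let $V_x=\{s\in V:s(x)=0\}$ and, as above, $E_x=\{s(x):s\in V\}$.

\begin{theorem}\label{thm:linear}
For almost every leaf $L$, the spaces $E_x$ form a parallel subbundle of the normal bundle. Moreover, for every $x\in L$ and non-zero $v\in T_xL$:
\begin{enumerate}
\item the map $s\mapsto\nabla_vs$ sends $V_x$ onto $E_x$, and
\item $(\nabla_vR)(e,v)v=0$ for all $e\in T_xL\oplus E_x$.
\end{enumerate}
\end{theorem}

Let $H=\Isom_0(X)$, with Lie algebra $\mf h$. Fix a unit speed geodesic $\gamma_0$ in $X$, and let $a_t=\exp(tA)$ be the transvections along it. Write $\mf h=\mf h_+\oplus\mf h_-\oplus\mf h_0$ according to the signs of the eigenvalues of $\ad A$. The group $\exp\mf h_0$ preserves $\gamma_0$.

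Let $\Fc$ be the space of isometries $\varphi$ from $X$ onto leaves, modulo $\Gamma$. It has compact fibers over $\Zc_k$, and $H$ acts on it by precomposition. Since $H$ is unimodular, $\mu$ lifts to an $H$-invariant probability measure on $\Fc$.

If $s\in V^0_\gamma$, then $\norm{s}_x$ is independent of $x\in\gamma$. Take an orthonormal basis $s_i$ of $V^0_\gamma$ for this norm and set
\begin{align*}
\Phi(\gamma)=\sum_i s_i\otimes s_i\in\Sym^2V.
\end{align*}
This tensor determines $V^0_\gamma$ and its norm. It is smooth in $\gamma$, because $V^0_\gamma$ is the kernel of the constant rank map $s\mapsto(s(x),\nabla_vs)$. For $\varphi\in\Fc$ define $\Phi_\varphi:H\to\Sym^2V$ by $\Phi_\varphi(h)=\Phi(\varphi h\gamma_0)$.

\begin{lemma}\label{lem:poly}
There is a finite dimensional space $\Ec$ of analytic functions on $H$, invariant under left translation, such that $\Phi_\varphi\in\Ec\otimes\Sym^2V$ for almost every $\varphi$.
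\end{lemma}

\begin{proof}
View the enveloping algebra $U(\mf h)$ as the algebra of left invariant differential operators. Suppose $D\in U(\mf h)$ has weight $\lambda$, that is $\Ad(a_t)D=e^{\lambda t}D$. Differentiating the identity $\Phi_\varphi(ha_t)=\Phi_\varphi(h)$ gives
\begin{align*}
(D\Phi_\varphi)(ha_t)=e^{\lambda t}(D\Phi_\varphi)(h).
\end{align*}
Let $F(\varphi)$ be the norm of $(D\Phi_\varphi)(1)$, measured with the jet norm at $\varphi\gamma_0(0)$. By~\eqref{eq:growth},
\begin{align*}
F(\varphi a_t)\geq e^{\lambda t-2C_0\abs t}F(\varphi).
\end{align*}
If $\abs\lambda>2C_0$, Poincar\'e recurrence forces $F=0$ almost everywhere. By Fubini's theorem and continuity, $D\Phi_\varphi\equiv0$ for almost every $\varphi$.

So $\Phi_\varphi$ is annihilated by the left ideal $I$ generated by $\mf h_0$ and the operators of weight $\abs\lambda>2C_0$. We have $U(\mf h)=U(\mf h_+)U(\mf h_-)U(\mf h_0)$. A product $D_+D_-$ of monomials lies in $I$ if $D_-$ has weight below $-2C_0$, and otherwise it lies in $I$ if $D_+$ has weight above $4C_0$. Thus $I$ has finite codimension.

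Let $\Ec$ be the space of functions annihilated by $I$, and let $1=D_1,\dots,D_l$ span $U(\mf h)/I$. For $f\in\Ec$, the vector $(D_if)$ satisfies a fixed linear differential equation with constant coefficients along each left invariant vector field. So $\Ec$ is finite dimensional and consists of analytic functions.
\end{proof}

\begin{lemma}\label{lem:rep}
For almost every leaf $L\cong X$, the universal cover $\wt H$ has a representation on $V$ with $h\Phi(\gamma)=\Phi(h\gamma)$ for all $h$ and $\gamma$. In this representation $V^0_{\gamma_0}=\ker A$.
\end{lemma}

\begin{proof}
Choosing a basis of $V$, we obtain an $H$-equivariant measurable map
\begin{align*}
\Fc\to(\Ec\otimes\Sym^2\Rb^d)/\GL_d(\Rb).
\end{align*}
The action of $H\times\GL_d(\Rb)$ on $\Ec\otimes\Sym^2\Rb^d$ is semialgebraic, so its orbits are locally closed. Each $H$-ergodic component of $\Fc$ therefore maps into one orbit (see~\cite[Chapters 2, 3]{RZ}).

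Let $H_1$ be the projection to $H$ of the stabilizer of a point in that orbit. It is closed with finitely many components, and $H/H_1$ has an invariant probability measure. By the Borel density theorem its Lie algebra is an ideal of the simple algebra $\mf h$. It is not finite, since $H$ is non-compact. So $H_1=H$. By Levi's theorem $\mf h$ lifts to the Lie algebra of the stabilizer of $\Phi_\varphi$, and this gives the representation.

The operator $A$ is diagonalizable over $\Rb$ on $V$, and $a_t$ acts isometrically on $V^0_{\gamma_0}$. So $V^0_{\gamma_0}\subset\ker A$.

For the converse, integrate $\Phi$ over the geodesics tangent to the unit vectors based in the unit ball about $x\in L$. By Corollary~\ref{cor:span} and analyticity the result is positive definite. It defines a norm $\norm\cdot'_x$ on $V$ with $\norm{hs}'_{hx}=\norm s'_x$. The distortion between $\norm\cdot'_x$ and $\norm\cdot_x$ is a finite measurable function on $\Zc_k$. By recurrence we may assume that it is bounded along $\gamma_0$ at some sequences of times tending to $+\infty$ and to $-\infty$.

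If $As=0$ then $\norm s'_x$ is constant on $\gamma_0$, so $\norm s_x$ is bounded along both sequences. Hence $s$ has no stable or unstable component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Since $H$ is transitive on unit vectors, we may take $x=\gamma_0(0)$ and $v=\gamma_0'(0)$. Let $p=\dim V^s_{\gamma_0}$ and $c=\dim V^0_{\gamma_0}$, so that $d=2p+c$.

We first claim that $\dim V_x=p+c$ and $A^2V_x\subset V_x$. Let $\alpha$ be the least positive eigenvalue of $\ad A$, so that all its eigenvalues lie in $\{0,\pm\alpha,\pm2\alpha\}$. An $\alpha$-eigenvector and its image under the Cartan involution at $x$ generate a copy of $\mf{sl}_2(\Rb)$. In it $2A/\alpha=\operatorname{diag}(1,-1)$, and $\mf{so}(2)$ fixes $x$.

By Corollary~\ref{cor:span}, $\ker A$ generates $V$ as an $\mf h$-module. So the eigenvalues of $2A/\alpha$ on $V$ are even integers. As an $\mf{sl}_2(\Rb)$-module, $V$ is therefore a sum of $c$ spaces of binary forms of even degrees $2j$, and the numbers $j$ add up to $p$.

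In such a summand $\ker A$ is spanned by $(x_1x_2)^j$. With $w=x_1+ix_2$, this is a multiple of $(w^2-\bar w^2)^j$. So the complex span of its $\SO(2)$-orbit has the basis $w^{2l}\bar w^{2j-2l}$, $0\leq l\leq j$. This span is an eigenspace of the rotation by $\pi/2$. That rotation anticommutes with $A$, so the span is $A^2$-invariant.

Thus the span of $\SO(2)V^0_{\gamma_0}$ has dimension $p+c$ and is $A^2$-invariant. It lies in $V_x$ because $\SO(2)$ fixes $x$. On the other hand $V_x\cap V^s_{\gamma_0}=0$, since non-zero stable Jacobi fields never vanish. So the span equals $V_x$, which proves the claim.

It follows that $E$ is a smooth bundle of rank $p$. The map $s\mapsto\nabla_vs$ from $V_x$ to $E_x$ has kernel $V^0_{\gamma_0}$, so it is onto. This is (1).

We have also shown that $V_x$ is the span of the spaces $V^0_\gamma$ with $x\in\gamma$. Hence $hV_x=V_{hx}$, and $\wt H$ acts on $E$ by $h(s(x))=(hs)(hx)$. Let $P_t$ be parallel transport along $\gamma_0$. For $s\in V_x$, the claim and the Jacobi equation give respectively
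\begin{align*}
s(\gamma_0(t))&=a_t\big((a_{-t}s)(x)\big)=-t\,a_t\big((As)(x)\big)+O(t^3),\\
s(\gamma_0(t))&=t\,P_t\nabla_vs+O(t^3).
\end{align*}
By (1), $a_te=P_te+O(t^2)$ for every $e\in E_x$. The same holds at each point of $\gamma_0$, so $a_t=P_t$ on $E_x$. In particular $E$ is parallel.

Now for $s\in V$ we have $P_t^{-1}s(\gamma_0(t))=(a_{-t}s)(x)$, so $R(s,\gamma_0')\gamma_0'=-A^2s$ along $\gamma_0$. The operator $R(\cdot,\gamma_0')\gamma_0'$ on $E$ therefore commutes with $a_t=P_t$. This proves (2) for $e\in E_x$. For $e\in T_xL$ it follows from Theorem~\ref{thm:sym}.
\end{proof}

\section{An osculating symmetric space}\label{sec:osc}

For almost every $z$ let $T_z=z\oplus E_{\pi(z)}$. Its dimension is almost everywhere equal to a constant $q$.

Suppose $X'=G/K$ is a rank one symmetric space of dimension $q$, with $G=\Isom(X')$, base point $o$, and Cartan decomposition $\mf g=\mf k\oplus\mf p$. Let $R_0$ be its curvature tensor on $\mf p=T_oX'$. Let $P$ be the compact manifold of linear isometric embeddings $f:\mf p\to T_xM$, $x\in M$, which we call \emph{frames}.

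\begin{definition}
A frame $f$ is \emph{osculating} if the map $\iota_f=\exp_x\circ f\circ\exp_o^{-1}:X'\to M$ is isometric and totally geodesic to infinite order at $o$. Given a subspace $\mf p_0\subset\mf p$, a frame is \emph{adapted to $z$} if $f(\mf p)=T_z$, $f(\mf p_0)=z$, and $f^*R=R_0$.
\end{definition}

The osculating frames form a compact set.

\begin{proposition}\label{prop:osc}
One can choose $X'$ and a Lie triple system $\mf p_0\subset\mf p$ so that, at every point of almost every leaf, adapted frames exist and are osculating. Parallel transport along the leaf preserves adapted frames.
\end{proposition}

\begin{proof}
On a product hull, $d\pi$ has image $T_z$ almost everywhere by Proposition~\ref{prop:tangent}. So a set of full measure is covered by countably many open subsets $O$ of product hulls of the following kind, which we call \emph{charts}. There are coordinates $(y,t)$ on $O$, with $y\in\Rb^q$, and local coordinates on $M$ in which
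\begin{align*}
\pi(y,t)=(y,\psi(y,t)).
\end{align*}
Let $\Sigma_t\subset M$ be the graph of $\psi(\cdot,t)$, and let $S\subset O$ be the support of $\mu|_O$.

Call a smooth function on $O$ \emph{negligible} if it vanishes almost everywhere. By Lemma~\ref{lem:flat} and continuity, it then vanishes to infinite order at every point of $S$. Since $d\pi$ has rank $q$ almost everywhere, $\partial_t\psi$ is negligible and $T_z=T_{\pi(z)}\Sigma_t$ for almost every $z=(y,t)$. We identify the tangent spaces of $\Sigma_t$ with $\Rb^q$ using $dy$.

\medskip
\noindent\emph{Claim. Suppose $b(y,t;w)$ is a polynomial in $w\in\Rb^q$ with smooth coefficients and $\partial_tb$ is negligible. If $b(z;\cdot)$ vanishes on the plane $z$ for almost every $z$, then $b$ is negligible.}
\medskip

Let $e(z):\Rb^k\to z$ be a smooth frame and $w(z,c)=dy(e(z)c)$. For each $c$ the function $b(z;w(z,c))$ is negligible. As $\partial_tb$ is also negligible, for $z_0=(y_0,t_0)\in S$ the function
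\begin{align*}
(t,c)\mapsto b\big(z_0;w(y_0,t,c)\big)
\end{align*}
vanishes to infinite order along $t=t_0$.

For almost every $z_0$, the $t$-directions form the kernel of $d\pi$ in $T_{z_0}O$. By Proposition~\ref{prop:tangent} this kernel is $\{\nabla s:s\in V_{\pi(z_0)}\}$. So Theorem~\ref{thm:linear}(1) shows that $(t,c)\mapsto w(y_0,t,c)$ is a submersion at $(t_0,c)$ when $c\neq0$. The polynomial $b(z_0;\cdot)$ thus vanishes to infinite order at a point, and the claim follows.

\medskip
We apply the claim twice. In both cases $b$ is a smooth expression in $y$, $\psi$, and the $y$-derivatives of $\psi$, so $\partial_tb$ is negligible.

First let $b(w)=\mathrm{II}(w,w)$, where $\mathrm{II}$ is the second fundamental form of $\Sigma_t$. Near $z_0\in S$ the leaf through $z_0$ lies in $O$. Also $\psi(y,t)-\psi(y,t_0)$ vanishes to infinite order at $z_0$. So geodesics tangent to $z_0$ have contact of infinite order with $\Sigma_{t_0}$, and $b(z_0;\cdot)$ vanishes on $z_0$. Hence $\mathrm{II}$ is negligible.

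Next let $b(w)$ be the linear map $e\mapsto(\nabla_wR)(e,w)w$ on $T\Sigma_t$. It is negligible by Theorem~\ref{thm:linear}(2) and the claim.

A tensor with the symmetries of $\nabla R$ is determined linearly by the values $\ip{(\nabla_wR)(e,w)w,e}$ (see~\cite[Chapter 2]{B}). Therefore, for $z_0\in S$, both $\mathrm{II}$ and the covariant derivative of the curvature of $\Sigma_{t_0}$ vanish to infinite order at $x=\pi(z_0)$. By the Ricci identity, the curvature tensor of $\Sigma_{t_0}$ at $x$ is annihilated by its own curvature operators. So it is the curvature tensor $R_0$ of a symmetric space $X'$, which is negatively curved and hence has rank one.

The Taylor series of a metric in normal coordinates is determined by the covariant derivatives of its curvature at the center. Moreover the exponential maps of $\Sigma_{t_0}$ and $M$ agree to infinite order at $0\in T_x\Sigma_{t_0}$. Thus every frame $f$ onto $T_x\Sigma_{t_0}$ with $f^*R=R_0$ is osculating, and $\iota_f(X')$ has contact of infinite order with $\Sigma_{t_0}$ at $x$.

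Along almost every leaf $T_z$ is parallel, by Theorem~\ref{thm:linear}. We have shown that $\nabla R$ vanishes on it almost everywhere, and so everywhere on the leaf. The isomorphism class of $(T_z,R|_{T_z},z)$ is therefore constant on leaves, and hence almost everywhere constant. This defines $X'$ and $\mf p_0$. Finally, being osculating passes from almost every point of a leaf to every point by continuity.
\end{proof}

\subsection{A lifted measure}
Identify $\mf h$ with $[\mf p_0,\mf p_0]\oplus\mf p_0\subset\mf g$, and from now on let $H\subset G$ be the corresponding connected group. It is simple with finite center. The centralizer $\mf z$ of $\mf h$ lies in $\mf k$, because $X'$ has rank one and $k\geq2$. Using the Killing form write
\begin{align*}
\mf g=\mf h\oplus\mf z\oplus\mf r.
\end{align*}
Then $\mf r$ is an $\mf h$-module without invariant vectors. We give $\mf g$ the inner product defined by the Cartan involution, and $P$ a $K$-invariant Riemannian metric.

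Each $\zeta\in\mf g$ defines a smooth vector field $\wh\zeta$ on $P$, depending linearly on $\zeta$. For $\zeta\in\mf k$ it rotates the frame. For $\zeta\in\mf p$ it parallel translates $f$ in the direction $f(\zeta)$. Let $f\star\zeta$ be the image of $f$ under the time one map of $\wh\zeta$.

Suppose $f$ is osculating. For $g\in G$ near $1$ let $j_f(g)\in P$ be the orthonormalization of $d(\iota_f\circ g)_o$. Then $j_f$ carries the left invariant field $\zeta$ to $\wh\zeta$, up to an error vanishing to infinite order at $1$. Consequently $[\wh\zeta,\wh\eta]=\wh{[\zeta,\eta]}$ at $f$, and for every $N$
\begin{align}\label{eq:group}
(f\star\zeta)\star\eta=j_f(e^\zeta e^\eta)+O\big((\abs\zeta+\abs\eta)^N\big).
\end{align}
By compactness the constants are uniform in $f$.

The frames adapted to $z$ form one orbit of the stabilizer of $\mf p_0$ in $K$. This group has Lie algebra $(\mf h\cap\mf k)\oplus\mf z$. Using its Haar measure, lift $\mu$ to a probability measure $\nu_0$ on $P$. Every frame in the support of $\nu_0$ is osculating.

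Over almost every leaf the adapted frames form a manifold parallelized by the unimodular algebra $\mf h\oplus\mf z$. So the fields from $\mf h$ integrate to a right action of $\wt H$ on the support of $\nu_0$, which preserves $\nu_0$. The action factors through $H$, since the kernel of $\wt H\to H$ lies in $\exp(\mf h\cap\mf k)$, which acts through $K$. It commutes with $\exp\mf z$.

\subsection{Nearby leaves}

\begin{lemma}\label{lem:commute}
For every $N$, uniformly over $f$ in the support of $\nu_0$ and $\eta\in\mf h$ with $\abs\eta\leq1$,
\begin{align*}
(f\star\zeta)\star\eta=(fe^\eta)\star(e^{-\ad\eta}\zeta)+O(\abs\zeta^N).
\end{align*}
\end{lemma}

\begin{proof}
By~\eqref{eq:group}, for any osculating $f_1$ the maps $(f_1\star\zeta)\star\delta\eta$ and $(f_1\star\delta\eta)\star(e^{-\delta\ad\eta}\zeta)$ of $(\delta,\zeta)$ agree to infinite order at the origin. So their $\delta$-derivatives at $\delta=0$ differ by $O(\abs\zeta^N)$. Taking $f_1=fe^{t\eta}$, we see that the path
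\begin{align*}
t\mapsto\big((fe^{t\eta})\star(e^{-t\ad\eta}\zeta)\big)\star(1-t)\eta,\qquad 0\leq t\leq1,
\end{align*}
has speed $O(\abs\zeta^N)$. It joins the two points in the statement.
\end{proof}

For the next lemma, discard a null set of leaves so that Proposition~\ref{prop:osc} applies, and so that the remaining plaques of each chart lie in $S$ and satisfy $T_z=T_{\pi(z)}\Sigma_t$ everywhere.

\begin{lemma}\label{lem:nearby}
Suppose $f_i,f_i'$ are frames adapted to points of a chart $O$ on different plaques, and both sequences converge to the same frame over a point of $O$. Then there are $h_i\to1$ in $H$, $c_i\to1$ in $\exp\mf z$, and non-zero $\zeta_i\to0$ in $\mf r$ such that, for every $N$,
\begin{align*}
f_i'=(f_ih_ic_i)\star\zeta_i+O(\abs{\zeta_i}^N).
\end{align*}
\end{lemma}

\begin{proof}
Replace $f_i$ by a closest point to $f_i'$ on its local orbit under $H\exp\mf z$, and let $\delta_i=\dist(f_i,f_i')>0$.

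Since $\partial_t\psi$ is negligible, the plane $f_i'(\mf p)$ is within $O(\delta_i^N)$ of a tangent plane of the graph $\Sigma_t$ associated with $f_i$. So it is within $O(\delta_i^N)$ of a tangent plane of $\iota_{f_i}(X')$. Thus $f_i'$ is within $O(\delta_i^N)$ of $d\iota_{f_i}\circ l_i$, where $l_i$ is a linear isometry from $\mf p$ to a tangent space of $X'$ which preserves curvature up to $O(\delta_i^N)$.

The orbit map of $R_0$ embeds $\mathrm O(\mf p)/K$ in the space of tensors. So $l_i$ is within $O(\delta_i^N)$ of the derivative at $o$ of some $g_i\in G$ with $g_i=1+O(\delta_i)$. Write $g_i=h_ic_ie^{\zeta_i}$ with $\zeta_i\in\mf r$. By~\eqref{eq:group},
\begin{align*}
f_i'=(f_ih_ic_i)\star\zeta_i+O(\delta_i^N).
\end{align*}
The choice of $f_i$ gives $\delta_i\leq\dist(f_ih_ic_i,f_i')\leq C\abs{\zeta_i}+O(\delta_i^2)$. Hence $\delta_i=O(\abs{\zeta_i})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:measure}}\label{sec:measure}

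Suppose a probability measure on $P$ is preserved by $\wh v$ for all $v$ in a subspace $\mf p_1\subset\mf p$, and $f(\mf p_1)\in\Zc_{\dim\mf p_1}$ almost surely. Then its image under $f\mapsto f(\mf p_1)$ is an invariant measure. Indeed, the map $(f,v)\mapsto(f(\mf p_1),f(v))$ intertwines the flow $(f\star tv,v)$ with $g_t$.

In particular the $H$-ergodic components of $\nu_0$ project to invariant measures on $\Zc_k$. Since $\mu$ is extreme, we can fix an ergodic component $\nu$ which projects to $\mu$. Let
\begin{align*}
\mf s=\Big\{\zeta\in\mf g:\int\wh\zeta F\,d\nu=0\text{ for all }F\in C^\infty(P)\Big\}.
\end{align*}
This is the set of $\zeta$ whose flow preserves $\nu$. It contains $\mf h$, and it is a subalgebra because the bracket relations hold on the support of $\nu$.

\begin{proposition}\label{prop:extra}
The space $\mf s\cap\mf p$ strictly contains $\mf p_0$.
\end{proposition}

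\begin{proof}
\emph{Step 1: two nearby generic points.} Let $u_t=\exp(tU)$, where $U\in\mf h$ is non-zero and nilpotent. By Moore's theorem~\cite[Chapter 2]{RZ}, $u_t$ is ergodic for $\nu$. By the theorems of Birkhoff and Egorov, there is a set $\Omega$ with $\nu(\Omega)>0.99$ on which the time averages of each continuous function converge uniformly.

Fix a small ball $B\subset H$ about $1$. By Fubini's theorem, a set of frames $f$ of positive measure satisfies $fh\in\Omega$ for more than nine tenths of the $h\in B$. Plaques have measure zero, so this set contains sequences $f_i,f_i'$ as in Lemma~\ref{lem:nearby}. By Lemma~\ref{lem:commute}, for $h\in B$,
\begin{align*}
f_i'h=(f_ih_ihc_i)\star\Ad(h^{-1})\zeta_i+O(\abs{\zeta_i}^N).
\end{align*}
We may assume that $\zeta_i/\abs{\zeta_i}$ converges to some $\zeta\in\mf r$. The conjugates of $U$ generate $\mf h$, so the analytic function $h\mapsto[U,\Ad(h^{-1})\zeta]$ is not identically zero. It is therefore bounded away from zero on nine tenths of $B$.

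For large $i$, choose $h$ in this last set so that $x_i=f_ih_ih$ and $y_i=f_i'h$ both lie in $\Omega$. After renaming $\zeta_i$, we have a constant $\kappa>0$ with
\begin{align*}
y_i=(x_ic_i)\star\zeta_i+O(\abs{\zeta_i}^N),\qquad\abs{[U,\zeta_i]}\geq\kappa\abs{\zeta_i}>0.
\end{align*}

\emph{Step 2: their divergence.} Fix a small $\epsilon>0$. The function $\zeta_i(t)=\Ad(u_{-t})\zeta_i$ is a non-constant polynomial of bounded degree with values in $\mf r$. Let $T_i$ be the first positive time with $\abs{\zeta_i(T_i)}=\epsilon$. Then $T_i\to\infty$. Comparing norms on the space of such polynomials gives $T_i\abs{\zeta_i'(0)}\leq C\epsilon$, so $T_i\leq C\abs{\zeta_i}^{-1}$. We claim that
\begin{align}\label{eq:drift}
\dist\big(y_iu_t,\ (x_iu_tc_i)\star\zeta_i(t)\big)\leq C\epsilon^2+o(1)
\end{align}
as $i\to\infty$, uniformly for $0\leq t\leq T_i$, with $C$ independent of $\epsilon$.

Write $u_t=e^{\ell A}k_0$, where $A\in\mf p_0$ is a unit vector, $k_0\in H\cap K$, and $0\leq\ell\leq C\log(2+t)$. The element $k_0$ is an isometry of $P$, and $(f\star\zeta)k_0=(fk_0)\star\Ad(k_0^{-1})\zeta$ exactly. So only the flow of $\wh A$ contributes an error.

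The operator $\ad A$ is symmetric. Let $\beta$ be its least positive eigenvalue, which does not depend on $A$. Since $\abs{e^{-\ell\ad A}\zeta_i}\leq\epsilon$,
\begin{align*}
\abs{e^{-(\ell-j)\ad A}\zeta_i}\leq\abs{\zeta_i}+\epsilon e^{-\beta j}\qquad\text{for }0\leq j\leq\ell.
\end{align*}
Let $\Lambda\geq2$ be a common Lipschitz constant for the flows of these fields $\wh A$ up to time one. Apply Lemma~\ref{lem:commute} on consecutive unit intervals. The left side of~\eqref{eq:drift} is then at most
\begin{align*}
C_N\sum_{0\leq j\leq\ell+1}\Lambda^j\big(\abs{\zeta_i}^N+\epsilon^Ne^{-N\beta j}\big).
\end{align*}
Now $\Lambda^\ell$ is bounded by a fixed power of $\abs{\zeta_i}^{-1}$. Choose $N\geq2$ larger than this power and with $e^{N\beta}>2\Lambda$. This gives~\eqref{eq:drift}.

\emph{Step 3: extra invariance.} For $F\in C^\infty(P)$, Equation~\eqref{eq:drift} and $c_i\to1$ imply
\begin{align*}
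F(y_iu_t)-F(x_iu_t)=\big(\wh{\zeta_i(t)}F\big)(x_iu_t)+O(\epsilon^2)+o(1).
\end{align*}
Pass to a subsequence along which $\epsilon^{-1}\zeta_i(T_i\sigma)$ converges to a polynomial $\xi_\epsilon(\sigma)$. It is bounded by one on $[0,1]$, and $\abs{\xi_\epsilon(1)}=1$. For $0<b\leq1$, integrate over $[0,bT_i]$, divide by $\epsilon T_i$, and let $i\to\infty$. Since $x_i,y_i\in\Omega$, we obtain
\begin{align*}
\int_0^b\int_P\wh{\xi_\epsilon(\sigma)}F\,d\nu\,d\sigma=O(\epsilon).
\end{align*}
Let $\xi$ be a limit of the polynomials $\xi_\epsilon$ as $\epsilon\to0$. For $\xi$ the integral vanishes for all $b$ and $F$. So $\xi(1)$ is a unit vector in $\mf w=\mf s\cap\mf r$.

\emph{Step 4: a new direction in $\mf p$.} Regard $\mf w$ as a space of Killing fields on $X'$, and restrict them to $X=\exp_o(\mf p_0)$. They are normal at $o$, and hence along $X$, because $\mf w$ is an $H$-module. Restriction is injective since $\mf w\cap\mf z=0$. Thus $\mf w\subset\Vc(X)$.

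Let $A\in\mf p_0$ be non-zero. Along the geodesic $e^{tA}o$, the jet of $\zeta\in\mf w$ in a parallel frame is the jet of $e^{-t\ad A}\zeta$ at $o$. Decomposing $\mf w$ into eigenspaces of $\ad A$, and using $H$-invariance for the other geodesics, we see that $\mf w$ is split.

The codimension of $X$ in $X'$ is at most $n-k$. So Lemma~\ref{lem:top}, with $W=\mf w$ and $W'=0$, shows that $\mf w^0_\gamma\neq0$ for some, and hence every, geodesic $\gamma$. In particular there is a non-zero $Z\in\mf w\cap\mf k$. As $Z\notin\mf z$, the space $[Z,\mf p_0]$ is non-zero. It lies in $\mf s\cap\mf r\cap\mf p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
We use downward induction on $k$, the case $k=n$ being trivial. We may assume that $\mu$ is extreme and is not carried by a compact leaf. Then $\mf p_1=\mf s\cap\mf p$ is a Lie triple system of dimension $k_1>k$.

The support of $\nu$ consists of osculating frames and is invariant under $\wh v$ for all $v\in\mf p_1$. So for $f$ in this support, the plane $f(\mf p_1)$ satisfies Cartan's criterion and lies in $\Zc_{k_1}$. Every tangent plane of its leaf lies in the image of an osculating frame, so the leaf is locally symmetric.

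The image of $\nu$ in $\Zc_{k_1}$ is an invariant measure, and $k_1$ is large. By induction, for almost every $f$ the plane $f(\mf p_1)$ is tangent to a geodesic submanifold $N$ which is locally symmetric or has dimension $k_1$. In the second case $N$ is the leaf of $f(\mf p_1)$, so it is again locally symmetric. Since $f(\mf p_0)\subset f(\mf p_1)$ and $\nu$ projects to $\mu$, the theorem follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:finite}}

\begin{lemma}\label{lem:isolation}
Suppose $N$ is a geodesic submanifold and $k\geq2$. Suppose $\mu_i\to\mu$ are the normalized volumes of compact leaves of $\Zc_k$, none of which is contained in $N$. Then the set of planes tangent to $N$ has $\mu$-measure zero.
\end{lemma}

\begin{proof}
Let $M_N$ be the quotient of $\wt M$ by the stabilizer of a lift of $N$, so that $N$ is embedded in $M_N$. The function $\rho=\frac12\dist(\cdot,N)^2$ is smooth and convex on $M_N$. Let $\mu_i'$ be the lift of $\mu_i$ to $\Gr_k(TM_N)$. Its mass over the unit neighborhood of $N$ is bounded independently of $i$, and it gives no mass to planes tangent to $N$.

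Let $z$ be a plane at $x$ which is close to $\Gr_k(TN)$ but not in it. Put $s=\nabla\rho(x)$. For $v\in z$ let $\sigma v$ be the component of $v$ in the normal space of $N$, parallel translated from the foot point of $x$. Then $(s,\sigma)\neq0$ and $d\rho(v)=\ip{s,\sigma v}$.

Let $v\in z$ be a unit vector. By the second variation formula,
\begin{align*}
\nabla^2\rho(v,v)=\int_0^1\abs{Y'}^2-\ip{R(Y,c')c',Y}\,dt\geq c_0\big(\abs{\sigma v}^2+\abs s^2\big)
\end{align*}
for a constant $c_0>0$. Here $c$ is the geodesic from the foot point to $x$, and $Y$ is a Jacobi field with $Y(0)\in TN$ and $Y(1)=v$. The right side is comparable to the squared distance from $v$ to the unit tangent bundle of $N$. That set is invariant under the geodesic flow, so this distance changes by a bounded factor in unit time. Writing $\rho_v(t)=\rho(\exp tv)$, we get a constant $c_1>0$ with
\begin{align*}
\pm\rho_v'(\pm1)\geq c_1\big(\abs{\sigma v}^2+\abs s^2\big)-\abs{\ip{s,\sigma v}}.
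\end{align*}

We claim that the right side is positive for a definite proportion of the unit vectors $v\in z$. If $\norm\sigma\geq4\abs s/c_1$, it is positive whenever $\abs{\sigma v}\geq\norm\sigma/2$. Otherwise the linear form $v\mapsto\ip{s,\sigma v}$ has norm at most $4\abs s^2/c_1$. Then the right side is positive on a band of definite width about the kernel of this form, which meets the unit sphere since $k\geq2$.

Let $\Omega_\epsilon$ be the set of pairs $(z,v)$ such that $z$ is within $\epsilon$ of $\Gr_k(TN)$ and $\rho_v'(-1)<0<\rho_v'(1)$. By convexity the sets $g_{2j}\Omega_\epsilon$, $j=0,1,2,\dots$, are disjoint. For some $c_2>0$, those with $j\leq c_2\log(1/\epsilon)$ lie over the unit neighborhood of $N$. Thus $\wh{\mu_i'}(\Omega_\epsilon)\leq C/\log(1/\epsilon)$.

By the claim, the open $\epsilon$-neighborhood of the planes tangent to $N$ has $\mu_i$-measure at most $C'/\log(1/\epsilon)$. Let $i\to\infty$ and then $\epsilon\to0$.
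\end{proof}

\begin{proposition}\label{prop:sequence}
Suppose $L_1,L_2,\dots$ are distinct geodesic submanifolds of the same large dimension $k$. Then infinitely many of them lie in one locally symmetric geodesic submanifold of dimension greater than $k$.
\end{proposition}

\begin{proof}
Pass to a subsequence whose normalized volumes converge to an invariant measure $\mu$. There are countably many geodesic submanifolds. So by Theorem~\ref{thm:measure} there is one, say $N$, whose tangent $k$-planes have positive measure and which is locally symmetric or $k$-dimensional. By Lemma~\ref{lem:isolation} it contains infinitely many $L_i$. Hence $\dim N>k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Order the locally symmetric geodesic submanifolds of large dimension by inclusion. Each lies in a maximal element, and by Proposition~\ref{prop:sequence} there are finitely many maximal elements. By the same proposition, only finitely many geodesic submanifolds of large dimension lie in none of them.
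\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:finite}, some locally symmetric geodesic submanifold $N$ properly contains a maximal geodesic submanifold. So $N=M$. Arithmeticity follows from Theorem~\ref{thm:arith}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kahler}]
Here $k=n-2>n/2$. So infinitely many of the hypersurfaces lie in a locally symmetric $N$ of dimension $n-1$ or $n$. In the first case $N$ has odd dimension and hence constant curvature. This is impossible, since a K\"ahler manifold of complex dimension at least two cannot have constant negative curvature.

So $M$ is locally symmetric and, being K\"ahler, complex hyperbolic. The same reasoning shows that the hypersurfaces are maximal, and Theorem~\ref{thm:arith} applies.
\end{proof}

\appendix

\section{Spheres of transverse subspaces}

\begin{proposition}\label{prop:adams}
Suppose $k\geq2$, $q\geq1$, and $\xi\mapsto Q(\xi)$ is a continuous map $S^{k-1}\to\Gr_q(\Rb^{2q})$ with $Q(\xi)\cap Q(\eta)=0$ whenever $\xi\neq\eta$. Then $q\geq k-1$ and $a(k)$ divides $q$.
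\end{proposition}

\begin{proof}
Let $\xi_\pm$ be the poles. For $v$ on the equator, $Q(v)$ is the graph of a linear map $B(v):Q(\xi_+)\to Q(\xi_-)$. By transversality $B(v)-B(-v)$ is invertible, so we obtain an odd map $S^{k-2}\to\GL_q(\Rb)$. The Borsuk--Ulam theorem, applied to its first column, gives $q\geq k-1$.

The odd map also trivializes the sum of $q$ copies of the tautological line bundle $\lambda$ over $\mathbb{RP}^{k-2}$. By Adams~\cite[Theorem 7.4]{A}, the class $\lambda-1$ has order $a(k)$ in $KO(\mathbb{RP}^{k-2})$. So $a(k)$ divides $q$.
\end{proof}

\end{document}
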